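\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}

\def\Z{{\mathbb Z}}
\def\Fpbar{{\overline{\mathbb F}_p}}
\def\Proj{{\mathbb P_k^1}}
\def\cO{{\mathcal O}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cN{{\mathcal N}}
\def\cW{{\mathcal W}}
\def\cM{{\mathcal M}}
\def\cAg{{\mathcal A_{g,1}}}
\def\cC{{\mathscr C}}

\begin{document}

\title[The rank of the Cartier operator in families]
{The rank of the Cartier operator on curves that vary in moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}


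\begin{abstract}
We prove that, in every positive characteristic, only finitely many curves
of a given genus $g\geq 2$ have $a$-number greater than $11g/12$.
Thus the Cartier operator has rank at least $g/12$ on the general member
of every non-isotrivial family. The lower bounds of Re and Elkin, by contrast,
decay as the characteristic grows. A family of Kummer covers of the projective
line shows that $11/12$ cannot be replaced by a constant less than $3/4$.
\end{abstract}

\maketitle

%=========================================================================
\section{Introduction}\label{sec:intro}
%=========================================================================
We work over an algebraically closed field $k$ of characteristic $p>0$.
Curves are smooth, projective and connected, unless they are called stable.
The isomorphism type of the $p$-torsion group scheme divides the moduli space
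$\cAg$ of principally polarized abelian varieties of dimension $g$ into
Ekedahl--Oort strata \cite{Oort}. A basic problem is to determine how these
strata meet the locus $\cM_g$ of Jacobians of curves.

The {\em $a$-number} $\dim_k\Hom(\alpha_p,A)$ of an abelian variety $A$ is
constant on each stratum. For the Jacobian of a curve $C$ of genus $g$ it equals
$$
a_C=g-\rank(\cC),
$$
where $\cC$ is the Cartier operator on $\HH^0(C,\Omega^1_C)$;
see \cite{Oda} and \cite[(5.2.8)]{LO}. Let $T_{g,a}\subset\cAg$ be the
closed locus where the $a$-number is at least $a$. Then $\cM_g\cap T_{g,a}$
is the set of isomorphism classes of curves of genus $g$ with
$\rank(\cC)\leq g-a$. Curves with $\cC=0$ are called {\em superspecial}.

Several results bound $m=\rank(\cC)$ from below.
Ekedahl \cite{Ekedahl} showed that $m=0$ forces $g\leq p(p-1)/2$.
Re \cite{Re} proved
$$
g\leq mp+(m+1)\frac{p(p-1)}2
\qquad\text{and}\qquad
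g<mp+\frac{p+1}{2}
$$
for non-hyperelliptic and for hyperelliptic curves, respectively.
Elkin \cite{Elkin} bounded $m$ for Kummer covers of $\Proj$ in terms of their
ramification data, obtaining $m>2g/p-2$ for hyperelliptic curves in odd
characteristic. The case $m=1$ was sharpened by Zhou \cite{Zhou} and, for
hyperelliptic curves, by Frei \cite{Frei}.

These lower bounds have size about $2g/p^2$ for arbitrary curves and at most
$2g/p$ for Kummer covers, and they say nothing when $p>2g$.
Some dependence on $p$ is unavoidable in a bound that holds for every curve.
For instance, if $p\equiv-1\pmod{4g+2}$, then $y^2=x^{2g+1}+1$ is a tame
quotient of the Hermitian curve and so is superspecial.

In this paper we show that, away from finitely many points of $\cM_g$, the
rank is at least a fixed fraction of the genus, whatever the characteristic.
The main result is the following.

\begin{thm}\label{thm:main}
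Let $g\geq2$ and $0\leq a\leq g$. If
\begin{equation}\label{eqn:main}
g-a<\frac{p+1}{p}\cdot\frac{g-1}{12},
\end{equation}
then $\cM_g\cap T_{g,a}$ is finite. In particular, for every $p$, only finitely
many curves of genus $g$ have $a$-number greater than $11g/12$.
\end{thm}

There is no assumption on gonality or on automorphisms. The right side of
\eqref{eqn:main} exceeds $2g/p$ once $p\geq29$ and $g\geq6$, so the theorem
gives new information for hyperelliptic curves and Kummer covers as well.
The exceptional curves are defined over finite fields, and their number
grows at most polynomially in $p$.

\begin{cor}\label{cor:exceptions}
Let $g\geq2$.
\begin{enumerate}
\item If a curve $C$ of genus $g$ cannot be defined over $\Fpbar$, then
$a_C\leq 11g/12$.
\item The number of curves of genus $g$ over $k$ with $a_C>11g/12$ is at most
$c_g\,p^{3g-3}$, where $c_g$ depends only on $g$.
\end{enumerate}
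\end{cor}

The theorem also applies to all Ekedahl--Oort strata up to a fixed
fraction of the dimension of $\cAg$.

\begin{cor}\label{cor:EO}
For $g\geq2$, an Ekedahl--Oort stratum of $\cAg$ of dimension at most
$(g-1)^2/288$ contains only finitely many points of $\cM_g$.
\end{cor}

The superspecial curves above show that ``finite'' cannot be replaced by
``empty'' in Theorem \ref{thm:main}. The next result shows that the constant
$12$ in \eqref{eqn:main} cannot be replaced by a number less than $4$.

\begin{thm}\label{thm:example}
Let $p$ be odd. Let $Q,R\in k[x]$ be coprime, with $Q$ monic of degree $2$ and
$\deg(R)\leq2$. Then the Kummer cover
$$
y^{p+1}=xQ(x)^p+R(x)^p
$$
has genus $p^2$, and its Cartier operator has rank $(p+1)^2/4$.
These curves form a locus of dimension at least $3$ in $\cM_{p^2}$.
\end{thm}

We do not determine the best constant between $4$ and $12$. Nor do we decide
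whether the finite sets in Theorem \ref{thm:main} are always empty when $g$ is
large in terms of $p$.

Theorem \ref{thm:main} follows from a slope inequality for families of curves,
Theorem \ref{thm:slope}. The model for it is Xiao's theorem \cite{Xiao} that, in
characteristic zero, the fixed part of a non-isotrivial family of Jacobians has
dimension at most $(5g+1)/6$. From Xiao we take an upper bound for the slopes of
subbundles of the Hodge bundle. The kernel of the Cartier operator, however,
need not come from a fixed abelian subvariety, and it need not have degree zero.
What replaces this property is Theorem \ref{thm:degree}: however small its rank,
the saturated image of the Cartier operator carries more than half of the degree
of its target. This identity comes from the two descriptions of the sheaf of
locally exact differentials which underlie its self-duality \cite{Raynaud}.
The Hasse--Witt map has been used before to relate the $p$-rank of a family to
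the semipositivity of its Hodge bundle; see \cite{Jang,Rossler,Positivity}.

Section \ref{sec:regular} collects the facts we need about regular differential
forms in a family. Section \ref{sec:cartier} extends the Cartier operator across
singular fibers and proves the degree identity. Theorem \ref{thm:main} and its
corollaries are proved in Section \ref{sec:rank}, and
Theorem \ref{thm:example} in Section \ref{sec:kummer}.

%=========================================================================
\section{Regular differential forms in families}\label{sec:regular}
%=========================================================================
The results of this section are known. Let $S$ be a curve over $k$.
By a {\em family} we mean a stable curve $\pi:X\to S$ of genus $g\geq2$,
in the sense of \cite{DM}, whose generic fiber is smooth.
It is {\em isotrivial} if its smooth closed fibers are all isomorphic.
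The total space $X$ is an integral projective surface and a local complete
intersection. The morphism $\pi$ is smooth outside the finite set of nodes of
its fibers.

Let $\omega$ be the relative dualizing sheaf. It is a line bundle of degree
$2g-2$ on the fibers, and we write $\omega^2$ for its self-intersection number.
The {\em Hodge bundle} $\cE:=\pi_*\omega$ is locally free of rank $g$, its
formation commutes with base change, and its dual is $\cE^\vee=R^1\pi_*\cO_X$.
Put
$$
\lambda:=\deg(\cE).
$$

\begin{thm}[Szpiro, Mumford]\label{thm:known}
For a family $\pi:X\to S$ the following hold.
\begin{enumerate}
\item The line bundle $\omega$ is nef.
\item One has $\omega^2\leq12\lambda$.
\item If $\pi$ is not isotrivial, then $\omega^2>0$, and hence $\lambda>0$.
\end{enumerate}
\end{thm}

For (1) and (3) see \cite[p.~56]{Szpiro}; for (1) see also
\cite[Theorem 0.4]{Keel}. Part (2) follows from Noether's formula
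$12\lambda=\omega^2+\delta$, where $\delta\geq0$ is the number of nodes in the
fibers of the minimal resolution of $X$ \cite[Theorem 5.10]{Mumford}.
The relative dualizing sheaf of that resolution is the pullback of $\omega$,
so the statements for $X$ and for its resolution are equivalent.

Let $F:S\to S$ be the absolute Frobenius morphism. It is finite and flat of
degree $p$. It becomes a $k$-morphism after twisting the $k$-structure of its
source, which changes neither degrees nor intersection numbers. For $n\geq0$,
the base change $\pi_n:X_n\to S$ of $\pi$ by $F^n$ is again a family.
Its Hodge bundle is $F^{n*}\cE$, and its relative dualizing sheaf $\omega_n$
satisfies
\begin{equation}\label{eqn:basechange}
\omega_n^2=p^n\omega^2.
\end{equation}

The next lemma is the simplest case of Xiao's method \cite{Xiao}.
Frobenius base change adapts it to characteristic $p$, as in \cite{SSZ}.
We include the proof.

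\begin{lemma}\label{lem:xiao}
Every nonzero coherent subsheaf $\cW\subset\cE$ satisfies
$$
(2g-2)\deg(\cW)\leq\rank(\cW)\,\omega^2.
$$
\end{lemma}
\begin{proof}
Put $r=\rank(\cW)$ and $\mu=\deg(\cW)/r$, and let $g_S$ be the genus of $S$.
For $n\geq0$ choose a line bundle $L$ on $S$ of degree
$\lfloor p^n\mu\rfloor-g_S$. By Riemann--Roch,
$$
\chi(F^{n*}\cW\otimes L^{-1})=r\bigl(p^n\mu-\deg(L)+1-g_S\bigr)>0.
$$
Since $F^{n*}\cW\subset F^{n*}\cE=\pi_{n*}\omega_n$, the line bundle
$\omega_n\otimes\pi_n^*L^{-1}$ has a nonzero section. As $X_n$ is integral, this
section defines an effective Cartier divisor $Z$.
By Theorem \ref{thm:known}(1) and \eqref{eqn:basechange},
$$
0\leq\omega_n\cdot Z
=p^n\omega^2-(2g-2)\bigl(\lfloor p^n\mu\rfloor-g_S\bigr).
$$
Divide by $p^n$ and let $n$ tend to infinity.
\end{proof}

%=========================================================================
\section{Cartier operator}\label{sec:cartier}
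%=========================================================================
Fix a family $\pi:X\to S$. Write $\pi':X'\to S$ and $\omega'$ for $\pi_1$ and
$\omega_1$, and let $\Phi:X\to X'$ be the relative Frobenius morphism.
It is finite, and $\pi'\circ\Phi=\pi$. For a local function $z$ on $X$, let $z'$
be its pullback by the projection $X'\to X$, so that $\Phi^*z'=z^p$.

Away from the nodes, the relative Cartier operator is an $\cO_{X'}$-linear map
$\cC:\Phi_*\omega\to\omega'$. If $x$ is an invertible \'etale coordinate on $X$
relative to $S$, it is given by
\begin{equation}\label{eqn:local}
\cC\Bigl(x^i\,\frac{dx}{x}\Bigr)=
\begin{cases}
(x')^{i/p}\,dx'/x' & \text{if $p\mid i$},\\
0 & \text{otherwise}.
\end{cases}
\end{equation}
The surface $X'$ is Cohen--Macaulay, so sections of $\omega'$ extend uniquely
across finite sets of closed points. Hence $\cC$ extends uniquely to all of $X'$.
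Let $d$ denote the composite $\cO_X\to\Omega^1_{X/S}\to\omega$.

The following is a case of the logarithmic Cartier isomorphism
\cite[Theorem 4.12]{Kato}. Exactness at the nodes is essential for us,
so we check it directly.

\begin{lemma}\label{lem:exact}
The sequence of $\cO_{X'}$-modules
$$
0\longrightarrow\cO_{X'}\xrightarrow{\ \Phi^*\ }\Phi_*\cO_X
\xrightarrow{\ d\ }\Phi_*\omega\xrightarrow{\ \cC\ }\omega'\longrightarrow0
$$
is exact.
\end{lemma}
\begin{proof}
On the smooth locus this is Cartier's theorem \cite[Theorem 7.2]{Katz}.
The sequence is compatible with \'etale localization on $X$ and on $S$.
Near a node we may therefore replace $\pi$ by $\Spec(A)\to\Spec(\Lambda)$, where
$$
A=\Lambda[x,y]/(xy-h),\qquad 0\neq h\in\Lambda,
$$
and $\Lambda$ is a Dedekind domain. Then $X'$ becomes the spectrum of
$A'=\Lambda[x',y']/(x'y'-h^p)$.

Put $e_i=x^i$ for $i\geq0$ and $e_i=y^{-i}$ for $i<0$. The $e_i$, $i\in\Z$, form
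a basis of $A$ over $\Lambda$, and $\omega$ is freely generated over $A$ by
$\theta=dx/x=-dy/y$. Define $e_i'$ and $\theta'$ in the same way for $A'$.
The three maps are $\Lambda$-linear, and
$$
\Phi^*(e_i')=e_{pi},\qquad d(e_i)=i\,e_i\theta,\qquad
\cC(e_i\theta)=
\begin{cases}
e'_{i/p}\theta' & \text{if $p\mid i$},\\
0 & \text{otherwise}.
\end{cases}
$$
The last formula may be checked on the dense open set where $x$ is invertible.
There it follows from \eqref{eqn:local}, because $y=h/x$ and $y'=h^p/x'$.
These formulas give exactness at each term.
\end{proof}

Taking direct images by $\pi'$, we obtain two maps of vector bundles on $S$:
$$
c:=\pi'_*(\cC):\cE\longrightarrow F^*\cE,\qquad
u:=R^1\pi'_*(\Phi^*):F^*\cE^\vee\longrightarrow\cE^\vee.
$$
On the geometric generic fiber $C$ of $\pi$, they are the linearizations of
the Cartier operator on $\HH^0(C,\Omega^1_C)$ and of Frobenius on
$\HH^1(C,\cO_C)$. The map $u$ is called the Hasse--Witt map.
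These two operators are adjoint under Serre duality \cite[\S10]{Serre}.
Maps of vector bundles on $S$ that agree generically are equal, so
\begin{equation}\label{eqn:transpose}
u=c^\vee.
\end{equation}
We call $m:=g-a_C$ the {\em generic Cartier rank} of $\pi$.
It is the generic rank of $c$.

In general the kernels of a map of vector bundles and of its transpose need
not have the same degree. Here they are isomorphic.

\begin{cor}\label{cor:kernels}
There is an isomorphism $\ker(c)\cong\ker(c^\vee)$ of vector bundles on $S$.
\end{cor}
\begin{proof}
Let $\cB\subset\Phi_*\omega$ be the image of $d$.
Lemma \ref{lem:exact} gives exact sequences
$$
0\to\cB\to\Phi_*\omega\to\omega'\to0,
\qquad
0\to\cO_{X'}\to\Phi_*\cO_X\to\cB\to0.
$$
The first shows that $\pi'_*\cB=\ker(c)$. The second yields the exact sequence
$$
0\to\pi'_*\cO_{X'}\to\pi_*\cO_X\to\pi'_*\cB\to
F^*\cE^\vee\xrightarrow{\ u\ }\cE^\vee.
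$$
The map $\pi'_*\cO_{X'}\to\pi_*\cO_X$ is the identity of $\cO_S$.
Hence $\pi'_*\cB\cong\ker(u)$, and we conclude by \eqref{eqn:transpose}.
\end{proof}

\begin{thm}\label{thm:degree}
Let $\cW\subset F^*\cE$ be the saturation of $c(\cE)$, and let $\ell\geq0$ be
the length of the torsion sheaf $\cW/c(\cE)$. Then $\cW$ has rank $m$, and
$$
2\deg(\cW)=(p+1)\lambda+\ell.
$$
\end{thm}
\begin{proof}
Put $\cN=\ker(c)$. Since $c(\cE)\cong\cE/\cN$, we have
\begin{equation}\label{eqn:first}
\deg(\cW)=\lambda-\deg(\cN)+\ell.
\end{equation}
The kernel of $c^\vee$ is the dual of $\coker(c)$. The quotient of $\coker(c)$
by its torsion subsheaf is the vector bundle $F^*\cE/\cW$.
Corollary \ref{cor:kernels} therefore gives $\cN\cong(F^*\cE/\cW)^\vee$.
As $\deg(F^*\cE)=p\lambda$, it follows that
\begin{equation}\label{eqn:second}
\deg(\cW)=p\lambda+\deg(\cN).
\end{equation}
Add \eqref{eqn:first} and \eqref{eqn:second}.
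\end{proof}

\begin{rmk}
If the generic fiber is ordinary, then $\cW=F^*\cE$, and the theorem reads
$\ell=(p-1)\lambda$. This is the degree of the Hasse invariant.
For Moret-Bailly's pencils of supersingular curves of genus $2$ \cite{MB}, one
has $m=1$ and $\cE=\cO(p)\oplus\cO(-1)$. Then $\cW=\cO(p^2)$, and the theorem
gives $\ell=p^2+1$, the number of fibers with superspecial Jacobian.
\end{rmk}

%=========================================================================
\section{Rank of the Cartier operator}\label{sec:rank}
%=========================================================================
Base change by $F$ multiplies $\omega^2$ by $p$. The factor $p+1$ in
Theorem \ref{thm:degree} compensates for this, and that is why the resulting
bound does not decay with $p$.

\begin{thm}\label{thm:slope}
A family of genus $g\geq2$ and generic Cartier rank $m$ satisfies
$$
m\,\omega^2\geq\frac{p+1}{p}\,(g-1)\,\lambda.
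$$
If the family is not isotrivial, then
$$
m\geq\frac{p+1}{p}\cdot\frac{g-1}{12}.
$$
\end{thm}
\begin{proof}
Let $\cW$ be as in Theorem \ref{thm:degree}. If $m=0$, then $\cW=0$ and
$\ell=0$, so $\lambda=0$ and the first inequality holds.
If $m>0$, apply Lemma \ref{lem:xiao} to the family $\pi'$ and the subsheaf
$\cW$ of its Hodge bundle $F^*\cE$. By \eqref{eqn:basechange} and
Theorem \ref{thm:degree},
$$
mp\,\omega^2\geq(2g-2)\deg(\cW)\geq(g-1)(p+1)\lambda.
$$
This proves the first inequality. If the family is not isotrivial, then
$\omega^2\leq12\lambda$ and $\lambda>0$ by Theorem \ref{thm:known},
and the second inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $N\geq3$ prime to $p$, and let $M$ be the fine moduli scheme of curves of
genus $g$ with level $N$ structure. It is quasi-projective, and each curve is
represented by a finite nonempty set of its points. Let $Z\subset M$ be the
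locus where the $a$-number is at least $a$. It is closed, being defined by the
minors of size $g-a+1$ of the Hasse--Witt map of the universal curve.

Suppose that $\cM_g\cap T_{g,a}$ is infinite. Then $Z$ contains an integral
closed subscheme $Z_0$ of dimension one. By the stable reduction theorem
\cite{DM}, there is a curve $S$, with function field finite over $k(Z_0)$, such
that the pullback of the universal curve to $k(S)$ extends to a family
$\pi:X\to S$. Its smooth fibers represent infinitely many isomorphism classes,
so it is not isotrivial. Its generic Cartier rank is at most $g-a$, because the
generic point of $Z_0$ lies in $Z$. Now Theorem \ref{thm:slope} contradicts
\eqref{eqn:main}.

Finally, if $a>11g/12$, then $12(g-a)\leq g-1$, and \eqref{eqn:main} holds for
every $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exceptions}]
Let $a$ be the least integer greater than $11g/12$.

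(1) The scheme $M$, its universal curve, and the closed subset $Z$ in the
preceding proof are defined over $\Fpbar$. Since $Z$ is finite, so are
all of its $k$-points.

(2) Let $\overline{\cM}_g$ be the stack of stable curves over $\Z$. There is a
finite surjective morphism from a scheme $Y$ to $\overline{\cM}_g$
\cite[Th\'eor\`eme 16.6]{LMB}. The scheme $Y$ is finite over the coarse moduli
space, hence projective over $\Z$ \cite{Knudsen}. Let $\cE$ be the Hodge bundle
on $Y$. Fix an ample line bundle $H$ on $Y$ and surjections
$$
(H^{-1})^{\oplus n}\to\cE^\vee,\qquad (H^{-1})^{\oplus n}\to\cE.
$$
These data do not depend on $p$. The reduced irreducible components of $Y_k$
have dimension at most $3g-3$. Since $Y$ is projective over $\Z$, the sum of
their $H$-degrees is bounded by a constant $D$ independent of $k$.

On $Y_k$, compose the Hasse--Witt map with the Frobenius pullback of the first
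surjection and the dual of the second:
$$
(H^{-p})^{\oplus n}\to F^*\cE^\vee\to\cE^\vee\to H^{\oplus n}.
$$
At every point the composite has the same rank as the Hasse--Witt map.
The locus $V\subset Y_k$ where this rank is at most $g-a$ is therefore the
common zero set of some sections of $H^e$, where $e=(g-a+1)(p+1)$.

On an integral projective variety of dimension $s$ and $H$-degree $b$, such a
zero set has at most $be^s$ irreducible components. Indeed, either all the
sections vanish, or one of them cuts out a divisor of degree $be$, and induction
on $s$ applies to its components. So $V$ has at most $De^{3g-3}$ irreducible
components. By Theorem \ref{thm:main}, the points of $V$ that represent smooth
curves form a finite open subset of $V$. Each of them is thus a component.
Since $e\leq2gp$, we may take $c_g=D(2g)^{3g-3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:EO}]
By \cite{Oort}, the strata are indexed by final types $[\nu_1,\ldots,\nu_g]$,
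where $\nu_0=0$ and $\nu_i-\nu_{i-1}\in\{0,1\}$. The stratum of this type has
dimension $\sum\nu_i$ and $a$-number $g-\nu_g$. Each of the values
$1,\ldots,\nu_g$ occurs among the $\nu_i$, so
$$
\frac{\nu_g^2}{2}\leq\sum_{i=1}^g\nu_i\leq\frac{(g-1)^2}{288}.
$$
Hence $\nu_g\leq(g-1)/12$, and Theorem \ref{thm:main} applies with $a=g-\nu_g$.
\end{proof}

%=========================================================================
\section{Kummer covers with Cartier operator of small rank}\label{sec:kummer}
%=========================================================================
In this section $\cC$ is the usual $p^{-1}$-linear Cartier operator of a single
curve. We compute it by the method of \cite[\S3]{Elkin}.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Put $f=xQ^p+R^p$, and let $C$ be the curve $y^{p+1}=f(x)$. The polynomial $f$ is
monic of degree $2p+1$, with derivative $Q^p$. A multiple root of $f$ would be a
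common root of $Q$ and $R$, so $f$ is squarefree. Since $p+1$ and $2p+1$ are
coprime, the cover $C\to\Proj$ is totally ramified over $\infty$ and over the
roots of $f$. It is unramified elsewhere. The Riemann--Hurwitz formula gives
$2g-2=-2(p+1)+(2p+2)p$, that is, $g=p^2$.

Consider the forms
$$
\eta_{i,j}:=\frac{x^j\,dx}{y^i},\qquad 1\leq i\leq p,\quad 0\leq j\leq 2i-2.
$$
Over a root of $f$, the order of $\eta_{i,j}$ is at least $p-i$. Over $\infty$
it is
$$
i(2p+1)-(j+1)(p+1)-1\geq p-i.
$$
So these forms are regular. They are linearly independent and there are $p^2$
of them, so they are a basis of $\HH^0(C,\Omega^1_C)$.

We have $y^{-i}=f^{p-i}/y^{p(p+1-i)}$. Expanding $f^{p-i}$ gives
$$
\cC(\eta_{i,j})=\frac1{y^{p+1-i}}
\sum_{s=0}^{p-i}\binom{p-i}{s}Q^sR^{p-i-s}\,\cC(x^{j+s}dx).
$$
In this sum $0\leq j+s\leq p+i-2\leq2p-2$. Hence $\cC(x^{j+s}dx)$ equals $dx$ if
$j+s=p-1$ and is zero otherwise. It follows that
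\begin{equation}\label{eqn:example}
\cC(\eta_{i,j})=\binom{p-i}{p-1-j}\,Q^{p-1-j}R^{j+1-i}\,\frac{dx}{y^{p+1-i}}
\end{equation}
if $i-1\leq j\leq p-1$, and that $\cC(\eta_{i,j})=0$ for the other values of $j$.

The binomial coefficients in \eqref{eqn:example} are nonzero modulo $p$.
The function $Q/R$ is not constant, so for fixed $i$ the forms
\eqref{eqn:example} are linearly independent. Different values of $i$ give
forms in different eigenspaces of the covering group. The number of $j$ with
$i-1\leq j\leq\min(2i-2,\,p-1)$ is $\min(i,\,p+1-i)$. Since $p$ is odd,
$$
\rank(\cC)=\sum_{i=1}^p\min(i,\,p+1-i)=\frac{(p+1)^2}{4}.
$$

It remains to count moduli. The pairs $(Q,R)$ form a variety of dimension $5$.
The branch locus determines $f$, whose derivative determines $Q$, and then $f$
determines $R$. A curve of genus at least $2$ has only finitely many cyclic
groups of automorphisms. Each one with quotient $\Proj$ determines a branch
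locus up to the action of $\mathrm{PGL}_2(k)$. In one such orbit, the branch
loci that contain $\infty$ form finitely many orbits of the two-dimensional
affine group. The map $(Q,R)\mapsto C$ to $\cM_{p^2}$ therefore has fibers of
dimension at most $2$, and its image has dimension at least $3$.
\end{proof}

\begin{rmk}
For these curves $(g-1)/\rank(\cC)=4(p-1)/(p+1)$, and $a_C/g$ tends to $3/4$ as
$p$ grows. This gives the limits on the constants stated in the abstract and in
Section \ref{sec:intro}.
\end{rmk}

%=========================================================================
\end{document}
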